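\documentclass{amsart}
\usepackage{amssymb}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\RR{\mathbb{R}}
\newcommand\XX{\mathbb{X}}
\newcommand\cH{\mathcal{H}}
\newcommand\cF{\mathcal{F}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cR{\mathcal{R}}
\newcommand\fA{\mathfrak{A}}
\newcommand\fI{\mathfrak{I}}
\newcommand\bx{\mathbf{x}}
\newcommand\by{\mathbf{y}}
\newcommand\ba{\mathbf{a}}
\newcommand\bX{\mathbf{X}}
\newcommand\bY{\mathbf{Y}}
\newcommand\bZ{\mathbf{Z}}
\newcommand\bal{\boldsymbol{\alpha}}
\newcommand\Ext{\mathsf{E}}
\newcommand\ep{\epsilon}
\newcommand\Op{\operatorname{Op}}
\newcommand\diam{\operatorname{diam}}
\newcommand\Ran{\operatorname{Ran}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
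\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}

\title[The Heisenberg ferromagnet at low energy]{Asymptotic completeness for the Heisenberg ferromagnet at low energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the spin $1/2$ Heisenberg ferromagnet on $\ZZ^3$ in a ground
state representation. We show that below a fixed positive energy the
scattering of magnons is asymptotically complete, however many magnons are
present. On this energy range the model is therefore unitarily equivalent to
a free Bose gas, and its scattering operator is unitary. The proof rests on a
low frequency interaction Morawetz estimate whose constant does not depend on
the number of magnons.
\end{abstract}

\maketitle

\section{Introduction}

We prove here that every state of sufficiently low energy of the three
dimensional quantum Heisenberg ferromagnet breaks up, as $t\to\pm\infty$, into
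freely moving spin waves. The energy threshold is independent of the number of
spin waves. We obtain this from a Morawetz estimate that bounds the total
amount of collision between them.

The description of the ferromagnet as a gas of spin waves, or \emph{magnons},
goes back to Bloch and to Dyson \cite{Dyson}. Scattering states with any
number of magnons were constructed by Hepp \cite{Hepp}; see also
\cite[\S XI.14]{RS}. Whether the scattering states are \emph{complete} is
known for two magnons, by work of Graf and Schenker \cite{GS}, and in one
dimension, where the Bethe ansatz applies \cite{BT}. For three or more magnons
in higher dimensions the problem has, as far as we know, remained open in
every energy range.

There are two difficulties. The proofs of completeness for $N$-body
Schr\"odinger operators \cite{SS,Graf,Der} use the fact that a collision does
not change the velocity of the center of mass, and this is false on a lattice.
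Moreover magnons are gapless, so a bound on the energy places no bound on
their number.

Let $\cH_N$ be the space of square summable functions on the $N$-element
subsets of $\ZZ^3$, a subset being the set of overturned spins, and let
$\cH=\bigoplus_{N\geq0}\cH_N$. Let $\sigma_{xy}$ exchange the sites $x$ and
$y$, and put $h_{xy}=1-\sigma_{xy}$. For $x\neq y$, $h_{xy}/2$ is the
projection on the singlet state of the two spins. The Hamiltonian is
$$
H=\sum_b h_b=\sum_{b=\{x,y\}}\big(\tfrac12-2\,\mathbf S_x\cdot\mathbf S_y\big),
$$
where $b$ runs over the nearest neighbor bonds. It is nonnegative, and bounded
on each $\cH_N$. We write $\psi_t=e^{-itH}\psi$.

On $\cH_1=\ell^2(\ZZ^3)$, $H$ is the nonnegative lattice Laplacian $\Delta$.
Let $\cF_N$ be the symmetric subspace of $\ell^2(\ZZ^{3N})$, let
$\cF=\bigoplus\cF_N$, and let $H_0$ act on $\cF_N$ as the nonnegative
Laplacian of $\ZZ^{3N}$. Define the contraction $J:\cF\to\cH$ by
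$$
(J\phi)(\{x_1,\dots,x_N\})=\sqrt{N!}\,\phi(x_1,\dots,x_N).
$$
The wave operators
$$
\Omega_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}Je^{-itH_0}
$$
exist, are isometric, and intertwine $H_0$ with $H$ \cite{Hepp,RS}.

\begin{thm}\label{thm1}
There is an $\ep_0>0$ such that
$$
1_{[0,\ep_0]}(H)\,\cH\subset\Ran\Omega_\pm .
$$
That is, for each $\psi\in1_{[0,\ep_0]}(H)\cH$ there are $\phi_\pm\in\cF$ with
$\|\psi_t-Je^{-itH_0}\phi_\pm\|\to0$ as $t\to\pm\infty$.
\end{thm}

The subspace in the theorem meets every $\cH_N$. Since the wave operators
commute with translations, the theorem has the following consequence.

\begin{cor}
The operators $\Omega_\pm$ map $1_{[0,\ep_0]}(H_0)\cF$ unitarily onto
$1_{[0,\ep_0]}(H)\cH$, and the scattering operator $\Omega_+^*\Omega_-$ is
unitary on the first of these spaces. The spectrum of $H$ in $(0,\ep_0]$ is
purely absolutely continuous. For every $N\geq2$ and almost every total
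momentum, there is no bound state of $N$ magnons with energy at most $\ep_0$.
\end{cor}

Our second result is the estimate from which Theorem~\ref{thm1} follows.

\begin{thm}\label{thm2}
There is an $\ep_0>0$ with the following property. For any four distinct sites
$x_1,\dots,x_4$ there is a constant $C$ such that
$$
\int_{-\infty}^\infty\sum_{a\in\ZZ^3}
\big\|h_{x_1+a,\,x_2+a}\,h_{x_3+a,\,x_4+a}\,\psi_t\big\|^2\,dt\leq C\|\psi\|^2
$$
for all $\psi\in1_{[0,\ep_0]}(H)\cH$.
\end{thm}

The integrand detects two singlets, and so two magnons carrying energy, at the
same place. It does not detect magnons of zero momentum, which only rotate the
ground state.

The proof of Theorem~\ref{thm2} is based on an idea of Vasy and Wunsch
\cite{VW}. They observed that a Morawetz commutator need not be positive in
the compact part of a scattering manifold, provided the wave has low
frequency. A Hardy or Poincar\'e inequality, together with weighted bounds for
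the spectral cutoff, shows that a long wave cannot concentrate there. The
error is then smaller than the positive term by a power of the wavelength,
whatever the geometry.

We let the collisions play the part of the compact region. We use a multiplier
whose commutator is positive for two \emph{free} magnons, and treat the whole
interaction as an error. Proposition~\ref{prop:main}, our counterpart of
\cite[Proposition~2.1]{VW}, shows that the error gains one power of the
wavelength. The new issue is uniformity in $N$. A multiplier summed over all
pairs of magnons produces, at each collision, an error from every distant
spectator. We therefore build the multiplier out of permutations of the sites.
This weights each magnon by its energy, and the spectators then contribute
their total energy instead of their number.

Several other ingredients have earlier sources. Two-particle Morawetz
multipliers are due to Colliander, Keel, Staffilani, Takaoka and Tao
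\cite{CKSTT}. The differential inequality in Lemma~\ref{lem:elliptic} is a
variant of one that Correggi, Giuliani and Seiringer \cite{CGS} used to compute
the free energy of this model at low temperature. Lemma~\ref{lem:poincare} is
the path argument of Diaconis and Saloff-Coste \cite{DSC}. The last step is
Kato's theory of smooth perturbations \cite{Kato}, which Iorio and O'Carroll
\cite{IO} applied to $N$ particles at a coupling that is small depending on
$N$. Completeness with an unbounded number of particles has been proved at
small coupling for some translation invariant systems \cite{BDM} and for the
massless spin-boson model \cite{DGK}; the Heisenberg model has no coupling
constant. For the construction of scattering states in gapped spin systems,
see \cite{BDN}.

We do not treat energies above $\ep_0$, and we do not compute $\ep_0$. Some
restriction on the energy is necessary in Theorem~\ref{thm1}, because two
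magnons of large total momentum form bound states \cite{Wortis}. In dimensions
one and two such bound states occur at arbitrarily low energy, so the
analogous statement is false there.

\section{Low frequency estimates}\label{sec:low}

\subsection{Notation and setting}
We write $|x|$ for the graph distance to the origin,
$\ang x=(1+\sum x_\nu^2)^{1/2}$, and $(\cdot,\cdot)$ for inner products. For an
operator $g$ we put $|g|^2=g^*g$. Let $\XX_k$ be the set of $k$-tuples of
distinct sites. For $\bx\in\XX_{2k}$ put
$$
h_\bx=h_{x_1x_2}h_{x_3x_4}\cdots h_{x_{2k-1}x_{2k}}\geq0.
$$

For a finite set $S\subset\ZZ^3$, let $\fA_S$ be the algebra of operators on
$\cH$ spanned by the permutations of $S$. Let $\hat g$ denote the restriction
of $g\in\fA_S$ to $\cH_1$, and $e_x$ the standard basis of $\cH_1$. Thus
$\hat h_{xy}=|e_x-e_y\rangle\langle e_x-e_y|$. Let $\fI^1_S\subset\fA_S$ be the
ideal of elements vanishing on $\cH_0$, and $\fI^2_S$ the ideal of elements
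vanishing on $\cH_0\oplus\cH_1$.

The irreducible representations of the permutations of $S$ that occur in $\cH$
correspond to the partitions $(|S|-m,m)$. The index $m$ indicates that the
spins in $S$ have total spin $|S|/2-m$. Only $m=0$ occurs in $\cH_0$, and
$m=0,1$ occur in $\cH_1$. Let $\Pi^k_S$ be the central projection on the
components with $m\geq k$. Then $g=\Pi^k_S\,g\,\Pi^k_S$ for $g\in\fI^k_S$, and
\begin{equation}\label{eq:Pi}
\Pi^k_S\leq C_{|S|}\sum_{\bx\in\XX_{2k}\cap S^{2k}}h_\bx,\qquad k=1,2.
\end{equation}
Indeed, the right side is central and nonnegative. It is nonzero on each
component with $m\geq k$, since that component contains a product of $m$
singlets and $|S|-2m$ parallel spins. In the same way, if $g,g'\in\fI_S^1$ are
self-adjoint, then
\begin{equation}\label{eq:order}
\hat g\leq\hat g'\ \Longrightarrow\ g\leq g'+\|g-g'\|\,\Pi^2_S.
\end{equation}
If $S\cap S'=\emptyset$, then $\fA_S$ and $\fA_{S'}$ commute, and
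$\fI^1_S\,\fI^1_{S'}\subset\fI^2_{S\cup S'}$. Finally, $\Pi^1_S$ is bounded by
the number of overturned spins in $S$. Hence $\sum_a\Pi^1_{S+a}\leq|S|N$ on
$\cH_N$. This crude bound will be used only to see that sums converge.

Our errors will be measured by
$$
\cR(S,S')=\begin{cases}
\Pi^2_S\Pi^1_{S'}+\Pi^1_S\Pi^2_{S'},&S\cap S'=\emptyset,\\
\Pi^2_{S\cup S'},&S\cap S'\neq\emptyset.\end{cases}
$$
We write $g=O(S,S')$ if $|(\phi,g\phi)|\leq C(\phi,\cR(S,S')\phi)$ for all
$\phi$, with an absolute constant $C$. For operators of bounded norm this holds
in two situations:
\begin{itemize}
\item $S\cap S'\neq\emptyset$ and $g\in\fI^2_{S\cup S'}$;
\item $S\cap S'=\emptyset$ and $g$ is the product of an element of $\fI^2_S$
and an element of $\fI^1_{S'}$, or the same with $S$ and $S'$ exchanged.
\end{itemize}

\subsection{Estimates}
In this section and the next, $L$ is a large parameter and
$$
\psi\in1_{[0,L^{-2}]}(H)\cH_N,\qquad T\geq L^2.
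$$
Constants denoted by $C$ and $c$ are independent of $L$, $N$, $\psi$ and $T$.
Fix a real Schwartz function $\vartheta$ with $\vartheta(0)=1$ whose Fourier
transform is supported in $[-1,1]$. Define a positive functional by
$$
\varrho(g)=\int_\RR\vartheta(t/T)^2(\psi_t,g\psi_t)\,dt .
$$
The quantity that we wish to bound is
\begin{equation}\label{eq:M}
\begin{gathered}
\cM=\sum_{\bx\in\XX_4}W(\bx)\varrho(h_\bx),\\
W(\bx)=L^{-9}\Big\langle\frac{x_1-x_3}L\Big\rangle^{-8}
\Big\langle\frac{x_2-x_1}L\Big\rangle^{-20}
\Big\langle\frac{x_4-x_3}L\Big\rangle^{-20}.
\end{gathered}
\end{equation}
The weight depends only on the shape $\bx^\flat=(x_1-x_3,x_2-x_1,x_4-x_3)$, and
is summable over shapes. Since $\sum_a\varrho(h_{\bx+a})\leq CN\varrho(1)$, we
have $\cM<\infty$.

The goal of this section is the following.

\begin{prop}\label{prop:main}
\textup{(a)} Let $S,S'$ have at most $28$ points each and diameters at most
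$\ell L$, where $\ell\geq1$. Then
$$
\sum_{a,a'\in\ZZ^3}\varrho\big(\cR(S+a,S'+a')\big)\leq C\ell^{14}\cM.
$$
\textup{(b)} For $a\in\ZZ^3$,
$$
L^{-6}\sum_{\substack{\bx\in\XX_4\\x_2-x_1=a}}
\Big\langle\frac{x_1-x_3}L\Big\rangle^{-8}
\Big\langle\frac{x_4-x_3}L\Big\rangle^{-20}\varrho(h_\bx)
\leq C\,\frac{|a|^2}{L^2}\Big\langle\frac aL\Big\rangle^8\cM.
$$
\end{prop}

In (a) the two sets are translated independently over the whole lattice, and
yet no factor of $N$ appears.

We start with a Poincar\'e inequality. For each $a\neq0$ fix a shortest path
from $0$ to $a$. Let $\gamma(x,a)$ be the set of bonds within distance $C_0$ of
its translate by $x$, where $C_0$ is a large absolute constant.

\begin{lemma}\label{lem:poincare}
If $y_0,\dots,y_n$ are distinct, then
\begin{equation}\label{eq:chain}
h_{y_0y_n}\leq4n\sum_{i=1}^nh_{y_{i-1}y_i}.
\end{equation}
If $|S|\leq4$ and $x,x+a\notin S$, then
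\begin{equation}\label{eq:path}
h_{x,x+a}\leq C|a|\sum_{b\in\gamma(x,a),\ b\cap S=\emptyset}h_b .
\end{equation}
Consequently
\begin{equation}\label{eq:poincare}
\sum_{x:\ x,\,x+a\notin S}h_{x,x+a}\leq C|a|^2\sum_{b\cap S=\emptyset}h_b .
\end{equation}
\end{lemma}

\begin{proof}
The transposition $\sigma_{y_0y_n}$ is a product of the $\sigma_{y_{i-1}y_i}$,
each used at most twice. Hence
$\|h_{y_0y_n}\phi\|\leq2\sum\|h_{y_{i-1}y_i}\phi\|$. Squaring and using
$h_{xy}^2=2h_{xy}$ gives \eqref{eq:chain}.

Any two sites are joined by five paths with no common vertex other than the
endpoints. So two sites outside $S$ at distance at most $5$ are joined outside
$S$ by a path of bounded length. Using these detours, we can change the fixed
path from $x$ to $x+a$ into a self-avoiding path of length at most $C|a|$ that
misses $S$ and uses only bonds of $\gamma(x,a)$. Now \eqref{eq:path} follows
from \eqref{eq:chain}. Each bond lies in $\gamma(x,a)$ for at most $C|a|$
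values of $x$, which gives \eqref{eq:poincare}.
\end{proof}

The spectral localization of $\psi$ enters through the next lemma. We shall
need the translated weights
$$
W_\bx(\by)=L^{-9}\ang{(\by^\flat-\bx^\flat)/L}^{-50}.
$$

\begin{lemma}\label{lem:elliptic}
For $k=4,6$, $\bx\in\XX_k$ and every $m$,
\begin{equation}\label{eq:mean}
\varrho(h_\bx)\leq C_m\sum_{\by\in\XX_k}L^{-3k}\ang{(\bx-\by)/L}^{-m}\varrho(h_\by).
\end{equation}
If $V$ is $W$ or one of the $W_\bx$, then
\begin{equation}\label{eq:cacc}
\sum_{\by\in\XX_4}V(\by)\sum_b\varrho(h_bh_\by h_b)
\leq CL^{-2}\sum_{\by\in\XX_4}V(\by)\varrho(h_\by).
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi(t)=\vartheta(t/T)\psi_t$. Its Fourier transform in $t$ is supported
in $[-2L^{-2},2L^{-2}]$, and $H\phi=i\phi'-iT^{-1}\vartheta'(t/T)\psi_t$. For
bounded $g\geq0$ the last term does not contribute to $\Re(\phi,gH\phi)$, so
Plancherel's theorem gives
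$$
\Re\varrho(gH)=\Re\int(\phi,g\,i\phi')\,dt\leq2L^{-2}\varrho(g).
$$

Put $F(\bx)=\varrho(h_\bx)$, and let
$\cL F(\bx)=\sum_b\big(F(\sigma_b\bx)-F(\bx)\big)$ be the generator of the
stirring process on $\XX_k$. We sum the identity
$$
h_bgh_b=(\sigma_bg\sigma_b-g)+h_bg+gh_b
$$
over $b$, with $g=h_\bx$, and obtain
\begin{equation}\label{eq:bochner}
0\leq\sum_b\varrho(h_bh_\bx h_b)\leq\cL F(\bx)+4L^{-2}F(\bx).
\end{equation}

The operator $\cL$ is symmetric. Applied to a function defined on all of
$\ZZ^{3k}$, it differs from $-\Delta$ by mixed second differences, one for each
pair of adjacent particles. Thus $|\cL V|\leq CL^{-2}V$. Summing
\eqref{eq:bochner} against $V$ proves \eqref{eq:cacc}.

Since $F$ is bounded, \eqref{eq:bochner} also gives $F\leq e^4e^{L^2\cL}F$. Let
$p_t$ be the kernel of $e^{t\cL}$. By Liggett's comparison inequality
\cite[Proposition~VIII.1.7]{Liggett}, the probability that all $k$ stirring
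particles lie in a given set at time $t$ is at most the corresponding
probability for $k$ independent simple random walks. Taking the set to be
$\{y_1,\dots,y_k\}$, we get $p_t(\bx,\by)\leq Ct^{-3k/2}$. Each particle by
itself performs a simple random walk, so for $t\geq1$
$$
\sum_{|\mathbf z-\bx|\geq r}p_t(\bx,\mathbf z)\leq C_m\ang{r/\sqrt t}^{-m}.
$$
In $p_{2t}(\bx,\by)=\sum_{\mathbf z}p_t(\bx,\mathbf z)p_t(\mathbf z,\by)$, each
$\mathbf z$ is at distance at least $|\bx-\by|/2$ from $\bx$ or from $\by$.
Hence $p_{L^2}(\bx,\by)\leq C_mL^{-3k}\ang{(\bx-\by)/L}^{-m}$, and
\eqref{eq:mean} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We first claim that, for $\bx\in\XX_4$ with $\diam\bx\leq\ell L$,
\begin{equation}\label{eq:growth}
\sum_a\varrho(h_{\bx+a})\leq C\ell^{12}\cM .
\end{equation}
By \eqref{eq:mean} the left side is at most
$C\sum_\by W_\bx(\by)\varrho(h_\by)$. If $|x_1-x_2|\leq L$ and
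$|x_3-x_4|\leq L$, then $W_\bx\leq C\ell^8W$, and we get the bound
$C\ell^8\cM$. In general, join $x_1$ to $x_2$ by at most $C\ell$ steps of
length at most $L$ that avoid $x_3$ and $x_4$. Apply \eqref{eq:chain} and
multiply by the commuting operator $h_{x_3x_4}$. Then do the same for the
second pair in each resulting term. This bounds $h_\bx$ by $C\ell^2$ times a
sum of at most $C\ell^2$ terms of the kind just treated, and proves
\eqref{eq:growth}.

In (a), the sets $S+a$ and $S'+a'$ intersect for at most $28^2$ values of
$a-a'$. These terms are bounded by \eqref{eq:Pi} and \eqref{eq:growth}. For the
others, by \eqref{eq:Pi} it suffices to estimate
$$
I=\sum_{a,a'}\varrho\big(h_{\bx+a}\,h_{y+a',\,y+a'+d}\big),
$$
where $\bx\in\XX_4$, $\diam\bx\leq\ell L$, $|d|\leq\ell L$, and the sum is over
those $a,a'$ for which the six sites are distinct. Apply \eqref{eq:mean} with
$k=6$ and sum over $a$ and $a'$. This gives
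$$
I\leq C\sum_{\by\in\XX_4}W_\bx(\by)\sum_{d'}L^{-3}\ang{(d'-d)/L}^{-6}
\sum_{z:\ z,\,z+d'\notin\by}\varrho(h_\by\,h_{z,z+d'}).
$$
We use \eqref{eq:poincare} in the sum over $z$. For $b\cap\by=\emptyset$ we
have $2h_\by h_b=h_bh_\by h_b$, so \eqref{eq:cacc} and \eqref{eq:growth} yield
$$
I\leq C\ell^2L^2\sum_\by W_\bx(\by)\sum_{b\cap\by=\emptyset}\varrho(h_\by h_b)
\leq C\ell^2\sum_\by W_\bx(\by)\varrho(h_\by)\leq C\ell^{14}\cM .
$$
This proves (a).

For (b), we apply \eqref{eq:cacc} with $V=W$ and keep only the bonds
$b=\{y_1,y'\}$ with $y'\notin\by$. For these, $h_bh_{y_1y_2}h_b=h_b$, because
the two sides agree on $\cH_0\oplus\cH_1$ and $\fI^2_S=0$ when $|S|=3$. Hence
$h_bh_\by h_b=h_bh_{y_3y_4}$. Summing over $y_2$ produces a factor of at least
$cL^3$. We conclude that the sum of the left side of (b) over the six unit
vectors $a$ is at most $CL^{-2}\cM$.

For general $a$, apply \eqref{eq:path} with $S=\{x_3,x_4\}$. Along
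$\gamma(x_1,a)$ the weight changes by a factor of at most $C\ang{a/L}^8$, and
each bond is used for at most $C|a|$ values of $x_1$. This gives (b).
\end{proof}

\section{Interaction Morawetz estimate}\label{sec:morawetz}

In this section we prove Theorem~\ref{thm2}. We use a second scale $R$, with
$$
L=\kappa R,\qquad\kappa\geq1.
$$
Both $\kappa$ and $R$ will be fixed at the end, and constants do not depend on
them. Points of $\ZZ^6$ are written $\bX=(X_1,X_2)$. We regard operators on
$\ell^2(\ZZ^6)$ as matrices, and let $\tau_\ba$ be the shift,
$(\tau_\ba f)(\bX)=f(\bX+\ba)$.

We begin with the multiplier for two free magnons. In three dimensions the
Morawetz commutator has no positivity to spare, and the effective mass of the
relative motion depends on the total momentum. We therefore straighten the
dispersion relation exactly.

\begin{lemma}\label{lem:free}
For large $R$ there are matrices $A$ and $B_j(s)$, $0\leq j\leq7$,
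$s\in[0,1]^6$, whose entries are bounded by
$C_mR^{-6}\ang{(\bX-\bY)/R}^{-m}$ for every $m$, such that
\begin{equation}\label{eq:free}
R^2\,i[\Delta,A]=\sum_j\int_{[0,1]^6}B_j(s)^*B_j(s)\,ds.
\end{equation}
Moreover $B_0(s)=w_s\sum_\ba\chi_s(\ba)\tau_\ba$, where $w_s$ is a
multiplication operator and
$$
w_s(\bX)\geq c\ang{(X_1-X_2)/R}^{-4},\qquad\sum_\ba\chi_s(\ba)=1,\qquad
|\chi_s(\ba)|\leq C_mR^{-6}\ang{\ba/R}^{-m}.
$$
\end{lemma}

\begin{proof}
We first work on $L^2(\RR^6)$, with position $\bx=(x_1,x_2)$ and momentum
$p=(p_1,p_2)$. Put $K=p_1+p_2$ and $q=(p_1-p_2)/2$. The Laplacian of the
lattice with mesh $1/R$ is the Fourier multiplier
$$
\Delta_R=\sum_{\nu=1}^34R^2\Big(1-\cos\frac{K_\nu}{2R}\Big)
+\sum_{\nu=1}^38R^2\cos\frac{K_\nu}{2R}\,\sin^2\frac{q_\nu}{2R}.
$$
Fix real $\chi,\zeta\in C_c^\infty(\RR^6)$ with $\chi(0)=1$ and $\zeta=1$ on the
support of $\chi$. Set
$$
\xi_\nu=\sqrt2\,q_\nu+\zeta(p)\Big(R\sqrt{8\cos\frac{K_\nu}{2R}}\,
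\sin\frac{q_\nu}{2R}-\sqrt2\,q_\nu\Big).
$$
The second term is $O(R^{-2})$ in $C_c^\infty$. So for large $R$ and each $K$,
the map $q\mapsto\xi$ is a diffeomorphism of $\RR^3$. On the support of $\chi$,
$\Delta_R$ equals $\xi\cdot\xi$ plus a function of $K$.

Let $\eta$ be the operator $i\nabla_\xi$, transported to the variables $(K,q)$
by the unitary change of variables. It commutes with $K$ and is canonically
conjugate to $\xi$. For $A_0=i[\xi\cdot\xi,\ang\eta]$ the classical Morawetz
identity in $\RR^3$ reads
\begin{equation}\label{eq:classical}
i[\xi\cdot\xi,A_0]=4\sum_\nu\big|\ang\eta^{-3/2}\xi_\nu\big|^2
+4\sum_\nu\big|\ang\eta^{-3/2}(\eta\times\xi)_\nu\big|^2+15\ang\eta^{-7}.
\end{equation}
The first two terms come from the Hessian of $\ang\eta$, and the last is minus
its bilaplacian.

If $f$ is a symbol of order $m$, then $f(\eta)$ is a pseudodifferential
operator of order $m$ in $q$, depending smoothly on $K$, with uniform symbol
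bounds. This is the invariance of the calculus under changes of variables
\cite[Theorem~18.1.17]{Hormander}; our change of variables is linear outside a
fixed compact set. Since $x_1-x_2=i\nabla_q$, the operator
$$
Q=\ang{x_1-x_2}^{-4}\ang\eta^{7/2}
$$
has order at most $0$. For a small constant $c>0$ we can therefore write
\begin{equation}\label{eq:root}
15\ang\eta^{-7}=\big|c\ang{x_1-x_2}^{-4}\big|^2
+\big|(15-c^2Q^*Q)^{1/2}\ang\eta^{-7/2}\big|^2 .
\end{equation}

Let $\mathcal B$ be the algebra of operators that are bounded together with all
their iterated commutators with $\bx$ and $p$. It contains the above
pseudodifferential operators of order $0$ and is closed under holomorphic
functional calculus. If $G\in\mathcal B$ and $\chi'\in C_c^\infty$, then
$G\chi'(p)$ and its iterated commutators with $\bx$ map $L^1$ to $H^8$, hence to
$L^\infty$. Thus $G\chi'(p)$ has a continuous kernel that is
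$O(\ang{\bx-\by}^{-m})$ for all $m$.

Put $\tilde A=\chi(p)A_0\chi(p)$. By \eqref{eq:classical} and \eqref{eq:root},
$$
i[\Delta_R,\tilde A]=\sum_{j=0}^7\tilde B_j^*\tilde B_j,\qquad
\tilde B_0=c\ang{x_1-x_2}^{-4}\chi(p).
$$
Here $\tilde A$ and the $\tilde B_j$ are finite sums of operators $G\chi'(p)$ as
above, with bounds uniform in $R$. Now sample the kernels:
$$
A(\bX,\bY)=R^{-6}\tilde A\Big(\frac\bX R,\frac\bY R\Big),\qquad
B_j(s)(\bZ,\bX)=R^{-6}\tilde B_j\Big(\frac{\bZ+s}R,\frac\bX R\Big).
$$
Since $\Delta_R$ is a difference operator with step $1/R$, \eqref{eq:free}
follows. The identity $\sum\chi_s(\ba)=\chi(0)=1$ is Poisson's formula.
\end{proof}

Next we turn matrices on $\ZZ^6$ into operators on $\cH$. Let
$g^z_{xy}=h_{xz}h_{yz}$ if $x\neq y$, and $g^z_{xx}=h_{xz}$. In all cases
$\hat g^z_{xy}=|e_x-e_z\rangle\langle e_y-e_z|$. For
$\alpha\in\ZZ^3\setminus\{0\}$ put
$$
u_X=e_{X+\alpha}-e_X,\qquad
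E^\alpha_{XY}=\tfrac12\big(g^X_{X+\alpha,Y+\alpha}-g^X_{X+\alpha,Y}\big).
$$
Then $E^\alpha_{XY}\in\fI^1_S$ for $S=\{X,Y\}+\{0,\alpha\}$, and
$$
\hat E^\alpha_{XY}=\tfrac12|u_X\rangle\langle u_Y|,\qquad
E^\alpha_{XX}=\tfrac12h_{X,X+\alpha}.
$$
Restricting to $\cH_1$, we find that
\begin{align}
[H,E^\alpha_{XY}]-(\Delta_X-\Delta_Y)E^\alpha_{XY}&\in\fI^2_S,\label{eq:rel1}\\
(E^\alpha_{ZX})^*E^\alpha_{ZY}-E^\alpha_{XY}&\in\fI^2_S.\label{eq:rel2}
\end{align}
In \eqref{eq:rel1}, $S$ consists of $\{X,Y\}+\{0,\alpha\}$ and its nearest
neighbors, at most $28$ sites in all. In \eqref{eq:rel2},
$S=\{X,Y,Z\}+\{0,\alpha\}$. The norms of both expressions are bounded by an
absolute constant.

Fix $\bal=(\alpha_1,\alpha_2)$ with $\alpha_i\neq0$, and let
$\ell=1+|\bal|/L$. Define
$$
\Gamma(\bX,\bY)=E^{\alpha_1}_{X_1Y_1}E^{\alpha_2}_{X_2Y_2}
$$
if the two sets $\{X_i,Y_i\}+\{0,\alpha_i\}$ are disjoint, and
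$\Gamma(\bX,\bY)=0$ otherwise. In either case $\Gamma(\bX,\bY)$ vanishes on
$\cH_0\oplus\cH_1$. For a matrix $B$ set
\begin{gather*}
\|B\|_*=\sum_\ba(1+|\ba|/L)^{14}\sup_\bX|B(\bX,\bX+\ba)|,\\
\Op_{\bal}(B)=\sum_{\bX,\bY}B(\bX,\bY)\,\Gamma(\bX,\bY),\qquad
n_{\bal}(B)^2=\sum_\bZ\varrho\Big(\Big|\sum_\bX B(\bZ,\bX)\,\Gamma(\bZ,\bX)\Big|^2\Big).
\end{gather*}
If $\|B\|_*<\infty$, then $\Op_{\bal}(B)$ is bounded on $\cH_N$, and its series
converges absolutely in the weak sense. Note that $n_{\bal}$ is a seminorm.

\begin{lemma}\label{lem:calculus}
If $\|B\|_*<\infty$, then
\begin{align}
\big|\varrho\big([H,\Op_{\bal}(B)]-\Op_{\bal}([\Delta,B])\big)\big|
&\leq C\ell^{14}\|B\|_*\cM,\label{eq:calc1}\\
\big|\varrho\big(\Op_{\bal}(B^*B)\big)-n_{\bal}(B)^2\big|
&\leq C\ell^{14}\|B\|_*^2\cM.\label{eq:calc2}
\end{align}
Moreover, for all $t$,
\begin{equation}\label{eq:calc3}
|(\psi_t,\Op_{\bal}(B)\psi_t)|\leq C\ell^4L^2\|B\|_*\|\psi\|^2.
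\end{equation}
\end{lemma}

\begin{proof}
Let $S_1,S_2$ be the sets of \eqref{eq:rel1} for the two factors of
$\Gamma(\bX,\bY)$. We claim that
$$
[H,\Gamma(\bX,\bY)]-(\Delta_\bX-\Delta_\bY)\Gamma(\bX,\bY)=O(S_1,S_2).
$$
If $S_1\cap S_2\neq\emptyset$, every term on the left lies in
$\fI^2_{S_1\cup S_2}$. If $S_1\cap S_2=\emptyset$, every $\Gamma$ that occurs is
given by the product formula, and the claim follows from the Leibniz rule and
\eqref{eq:rel1}.

Multiply by $B(\bX,\bY)$ and sum. For fixed $\ba=\bY-\bX$, the sets $S_1$ and
$S_2$ are translates, by $X_1$ and $X_2$, of two fixed sets of diameter at most
$C\ell L(1+|\ba|/L)$. So Proposition~\ref{prop:main}(a) applies to the sum over
$\bX$, and \eqref{eq:calc1} follows.

Similarly, let $S_1,S_2$ be the sets of \eqref{eq:rel2}. The same two cases give
$$
\Gamma(\bZ,\bX)^*\,\Gamma(\bZ,\bY)-\Gamma(\bX,\bY)=O(S_1,S_2).
$$
Multiply by $\overline{B(\bZ,\bX)}B(\bZ,\bY)$, and sum first over $\bZ$ with
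$\bX-\bZ$ and $\bY-\bZ$ fixed. This proves \eqref{eq:calc2}.

For \eqref{eq:calc3}, a nonzero $\Gamma(\bX,\bX+\ba)$ is bounded as a quadratic
form by $C\Pi^1_{S_1}\Pi^1_{S_2}$, where
$S_i=\{X_i,X_i+a_i\}+\{0,\alpha_i\}$ are disjoint. Use \eqref{eq:Pi}, and then
\eqref{eq:poincare} once for each factor. The sum over $\bX$ is at most
$$
C\ell^4L^4(1+|\ba|/L)^4\sum_{b\cap b'=\emptyset}h_bh_{b'}.
$$
Since $-(h_bh_{b'}+h_{b'}h_b)\leq2h_b+2h_{b'}$ and each bond meets boundedly
many others, the last sum is at most $H^2+CH$. Its expectation in $\psi_t$ is at
most $CL^{-2}\|\psi\|^2$.
\end{proof}

We now pair the commutator with the solution. The matrices of
Lemma~\ref{lem:free} have $\|\cdot\|_*\leq C$. Integration by parts in $t$ and
\eqref{eq:calc3} give
$$
\big|\varrho\big([H,\Op_{\bal}(A)]\big)\big|\leq C\ell^4L^2\|\psi\|^2 .
$$
Apply $\Op_{\bal}$ to \eqref{eq:free}, use \eqref{eq:calc1} and
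\eqref{eq:calc2}, and drop the nonnegative terms with $j\geq1$. We obtain
\begin{equation}\label{eq:onealpha}
\int n_{\bal}(B_0(s))^2\,ds\leq CR^2\ell^{14}\big(L^2\|\psi\|^2+\cM\big).
\end{equation}

Define
\begin{gather*}
\mu(\bal)=L^{-9}\ang{\alpha_1/L}^{-20}\ang{\alpha_2/L}^{-20},\qquad
w(\bZ)=\ang{(Z_1-Z_2)/L}^{-4},\\
\tn B^2=\sum_{\bal}\mu(\bal)\,n_{\bal}(B)^2 .
\end{gather*}
Then $\sum_{\bal}\mu(\bal)\ell^{14}\leq CL^{-3}$. The operator $\Gamma(\bZ,\bZ)$
is the projection $h_\bx/4$ with $\bx=(Z_1,Z_1+\alpha_1,Z_2,Z_2+\alpha_2)$ when
these sites are distinct, and is $0$ otherwise. Hence
\begin{equation}\label{eq:Mw}
\cM=4\tn w^2 .
\end{equation}
Let $\chi_s$ also denote the operator $\sum\chi_s(\ba)\tau_\ba$. Since
$w\leq C\kappa^4w_s$, summing \eqref{eq:onealpha} against $\mu$ gives
\begin{equation}\label{eq:smoothed}
\int\tn{w\chi_s}^2\,ds\leq C\kappa^8R^2L^{-3}\big(L^2\|\psi\|^2+\cM\big).
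\end{equation}
The factor $R^2L^{-3}$ is the gain of one power of the wavelength. It remains to
remove the smoothing operator $\chi_s$.

\begin{lemma}\label{lem:shift}
For $\ba=(a_1,a_2)\in\ZZ^6$,
$$
\tn{w(1-\tau_\ba)}^2\leq C\ang{\ba/L}^{16}\big(|\ba|^2L^{-2}+L^{-3}\big)\cM.
$$
\end{lemma}

\begin{proof}
The left side is
$$
\sum_{\bal,\bZ}\mu(\bal)w(\bZ)^2\varrho(|D|^2),\qquad
D=\Gamma(\bZ,\bZ)-\Gamma(\bZ,\bZ+\ba).
$$
Let $S_i=\{Z_i,Z_i+a_i\}+\{0,\alpha_i\}$. If $S_1\cap S_2\neq\emptyset$, then
$|D|^2=O(S_1,S_2)$. Otherwise put $E_i=E^{\alpha_i}_{Z_iZ_i}$ and
$E_i'=E^{\alpha_i}_{Z_i,Z_i+a_i}$. Then $D=(E_1-E_1')E_2+E_1'(E_2-E_2')$, so
$$
|D|^2\leq2|E_1-E_1'|^2|E_2|^2+2|E_1'|^2|E_2-E_2'|^2 .
$$
On $\cH_1$ we have $|E_i-E_i'|^2=\frac12|v\rangle\langle v|$, where
$$
v=u_{Z_i}-u_{Z_i+a_i}
=(e_{Z_i+\alpha_i}-e_{Z_i+\alpha_i+a_i})-(e_{Z_i}-e_{Z_i+a_i}).
$$
Hence \eqref{eq:order} gives
\begin{align*}
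|E_i-E_i'|^2&\leq h_{Z_i,Z_i+a_i}+h_{Z_i+\alpha_i,Z_i+\alpha_i+a_i}+C\Pi^2_{S_i},\\
|E_1'|^2&\leq\tfrac12h_{Z_1+a_1,Z_1+a_1+\alpha_1}+C\Pi^2_{S_1}.
\end{align*}
Also $|E_2|^2=\frac12h_{Z_2,Z_2+\alpha_2}$. Thus $|D|^2$ is at most
$C\cR(S_1,S_2)$ plus four terms $h_\bx$. In each of these, we may order the pairs
so that $x_2-x_1=a_i$ and $x_4-x_3=\alpha_j$, where $\{i,j\}=\{1,2\}$. Terms with
$a_i=0$ vanish.

By Proposition~\ref{prop:main}(a), all the terms $\cR(S_1,S_2)$ contribute at
most $CL^{-3}\ang{\ba/L}^{14}\cM$. In each of the other four terms,
$$
w(\bZ)^2\leq C\ang{\ba/L}^8\ang{\alpha_i/L}^8\ang{(x_1-x_3)/L}^{-8}.
$$
Summing over $\alpha_i$ with $\bx$ fixed produces a factor $CL^3$. What remains is
at most $C\ang{\ba/L}^8$ times the left side of Proposition~\ref{prop:main}(b),
with $a=a_i$.
\end{proof}

Since $\sum\chi_s(\ba)=1$, we have
$w=w\chi_s+\sum_\ba\chi_s(\ba)\,w(1-\tau_\ba)$. Lemma~\ref{lem:shift} and the
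bound on $\chi_s(\ba)$ give
$$
\tn w\leq\tn{w\chi_s}+C\kappa^{-1}\cM^{1/2}.
$$
Square this, integrate in $s$, and use \eqref{eq:Mw} and \eqref{eq:smoothed}. The
result is
$$
\cM\leq C\kappa^5R^{-1}L^2\|\psi\|^2+C\big(\kappa^5R^{-1}+\kappa^{-2}\big)\cM .
$$
We choose first $\kappa$ and then $R$ so large that the last coefficient is at
most $1/2$. This fixes $L$, and we set $\ep_0=L^{-2}$. Since $\cM$ is finite, we
obtain $\cM\leq C\|\psi\|^2$, with $C$ independent of $N$ and $T$.

Let $T\to\infty$ in \eqref{eq:M} and use Fatou's lemma. The weight $W$ is
positive and translation invariant, and $h_\bx^2=4h_\bx$, so the estimate of
Theorem~\ref{thm2} holds for $\psi\in\cH_N$. All the operators in it preserve
$N$, so we may sum over $N$. Theorem~\ref{thm2} is proved.\qed

\section{Asymptotic completeness}\label{sec:complete}

We now deduce Theorem~\ref{thm1}, with the same $\ep_0<1$. The range of
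$\Omega_\pm$ is closed, so it suffices to treat
$\psi\in1_{[0,\ep_0]}(H)\cH_N$ for a fixed $N\geq2$. From here on, constants may
depend on $N$. We let $H_0$ act on all of $\ell^2(\ZZ^{3N})$, and regard elements
of $\cH_N$ as symmetric functions on $\XX_N$. Let
$$
\mathcal D=\{\bx\in\ZZ^{3N}:\ |x_i-x_j|\leq1\text{ for some }i\neq j\}.
$$

Theorem~\ref{thm2} controls only second differences of $\psi_t$ at a collision.
To compare $H$ with $H_0$, we extend $\psi_t$ to coincident points in such a way
that only these differences appear in the error.

\begin{lemma}\label{lem:extension}
There is a bounded operator $\Ext:\cH_N\to\ell^2(\ZZ^{3N})$ with
$\Ext\varphi=\varphi$ on $\XX_N$, for which $G=H_0\Ext-\Ext H$ has the following
properties. The function $G\varphi$ is supported in $\mathcal D$, and
\begin{equation}\label{eq:G}
\|G\varphi\|^2\leq C\sum_{\diam\Lambda\leq C}\|\Pi^2_\Lambda\varphi\|^2 .
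\end{equation}
\end{lemma}

\begin{proof}
For each $\bx\in\ZZ^{3N}$ choose distinct sites $z_1,\dots,z_N$, different from
all the $x_j$, with $|z_i-x_i|\leq2N$. For $I\subset\{1,\dots,N\}$, let $\bx^I$
have entries $x_i$ for $i\in I$ and $z_i$ for $i\notin I$. For a function $\phi$
put
$$
\delta_I\phi=\sum_{I'\subset I}(-1)^{|I\setminus I'|}\phi(\bx^{I'}),
\qquad\text{so that}\qquad\phi(\bx)=\sum_I\delta_I\phi .
$$
Define $\Ext\varphi(\bx)$ to be the sum of $\delta_I\varphi$ over those $I$ for
which the $x_i$, $i\in I$, are distinct. This uses only values of $\varphi$ on
$\XX_N$. Clearly $\Ext$ is bounded, $\Ext\varphi=\varphi$ on $\XX_N$, and
$G\varphi=0$ outside $\mathcal D$.

Fix $\bx$. Let $\Lambda_1,\dots,\Lambda_r$ be the connected components of the
union of the balls $\{y:|y-x_i|\leq2N+1\}$, and let
$I_k=\{i:x_i\in\Lambda_k\}$. The number $G\varphi(\bx)$ depends only on the
restriction $\varphi^\bx$ of $\varphi$ to the configurations having $|I_k|$
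points in $\Lambda_k$ for each $k$. It is a linear functional of $\varphi^\bx$ of
norm at most $C$.

The space of these restrictions is a tensor product over $k$, and
$\Pi^2_{\Lambda_k}$ acts on the $k$-th factor. Its kernel there consists of the
components with $m\leq1$. These are the additive functions, whose value on a
subset of $\Lambda_k$ is the sum over that subset of some function $f_k$. So the
common kernel of the $\Pi^2_{\Lambda_k}$ is spanned by the restrictions to
distinct points of the functions
\begin{equation}\label{eq:additive}
\phi(\by)=\prod_{k=1}^r\sum_{i\in I_k}f_k(y_i).
\end{equation}

We claim that $G\varphi(\bx)=0$ when $\varphi^\bx$ is such a restriction. Each set
$I$ omitted in the definition of $\Ext\varphi$, at $\bx$ or at one of its
neighbors, contains two indices from the same $I_k$. For such $I$ we have
$\delta_I\phi=0$. Thus $\Ext\varphi=\phi$ at these points, and
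$H_0\Ext\varphi(\bx)=H_0\phi(\bx)$.

Next, $H\varphi=H_0\phi$ at the points $\by\in\XX_N$ with $|y_i-x_i|\leq2N$.
Indeed, the two differ only by the forbidden jumps between adjacent particles
$y_i$ and $y_j$. These contribute $f_k(y_i)-f_k(y_j)$ and $f_k(y_j)-f_k(y_i)$
times the same factor, and cancel. On this region $H_0\phi$ is again a sum of
functions of the form \eqref{eq:additive}. Hence
$\Ext H\varphi(\bx)=H_0\phi(\bx)$, which proves the claim.

It follows that
$$
|G\varphi(\bx)|^2\leq C\sum_k\|(\Pi^2_{\Lambda_k}\varphi)^\bx\|^2 .
$$
Each $\Lambda_k$ has diameter at most $C$, and each configuration enters the
right side for at most $C$ values of $\bx$. Summing over $\bx$ gives
\eqref{eq:G}.
\end{proof}

Up to translation there are finitely many sets $\Lambda$ in \eqref{eq:G}. By
\eqref{eq:Pi} and Theorem~\ref{thm2}, we therefore have
\begin{equation}\label{eq:GL2}
\int_\RR\|G\psi_t\|^2\,dt<\infty .
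\end{equation}

We also need a smoothing estimate for the free evolution. Let
$P=1_{[0,1]}(H_0)$. Then
\begin{equation}\label{eq:kato}
\Big\|\int e^{itH_0}P\,1_{\mathcal D}f(t)\,dt\Big\|^2\leq C\int\|f(t)\|^2\,dt.
\end{equation}
To see this, it is enough to replace $1_{\mathcal D}$ by the indicator function
$1_{ij}$ of $\{|x_i-x_j|\leq1\}$. Let $K$ be the total momentum of the particles
$i$ and $j$, and let $P_{ij}$ be the projection on the set where
$|\cos(K_\nu/2)|\geq1/2$ for all $\nu$. On the range of $P$ every momentum
component is at most $\pi/3$ in absolute value, so $P=PP_{ij}$. For fixed $K$, the
relative motion of the pair has a kernel of modulus
$$
\prod_{\nu=1}^3\big|J_{n_\nu}\big(4t\cos(K_\nu/2)\big)\big|,
$$
where $n$ is the displacement and $J_{n_\nu}$ is the Bessel function. Hence
$\|1_{ij}e^{itH_0}P_{ij}1_{ij}\|\leq C\ang t^{-3/2}$. Expanding the square and
using Young's inequality gives \eqref{eq:kato}.

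Now
$$
\frac d{dt}\,Pe^{itH_0}\Ext\psi_t=ie^{itH_0}P\,1_{\mathcal D}\,G\psi_t .
$$
By \eqref{eq:GL2} and \eqref{eq:kato}, the limits
$\phi^0_\pm=\lim_{t\to\pm\infty}Pe^{itH_0}\Ext\psi_t$ exist.

It remains to see that $(1-P)\Ext\psi_t\to0$. The function $\|G\psi_t\|$ is
Lipschitz and square integrable, so it tends to $0$ as $t\to\pm\infty$. The same
holds with $H^n\psi$ in place of $\psi$. Therefore
$$
f(H_0)\Ext\psi_t-\Ext f(H)\psi_t\to0
$$
for polynomials $f$. Since $H$ and $H_0$ are bounded here, it holds for all
continuous $f$. Choosing $f=0$ on $[0,\ep_0]$ and $f=1$ on $[1,\infty)$ gives the
assertion.

We have shown that $\Ext\psi_t-e^{-itH_0}\phi^0_\pm\to0$. Let $\phi_\pm$ be
$(N!)^{-1/2}$ times the symmetrization of $\phi_\pm^0$. The symmetrization of
$\Ext\psi_t$ still equals $\psi_t$ on $\XX_N$, so restriction to $\XX_N$ gives
$$
\|\psi_t-Je^{-itH_0}\phi_\pm\|\to0\qquad\text{as }t\to\pm\infty .
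$$
Thus $\psi=\Omega_\pm\phi_\pm$, and Theorem~\ref{thm1} is proved.\qed

\end{document}
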